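# Multivariate convex regression in high dimensions: global risk bounds and the shape of the support

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how many observations are needed to estimate a bounded convex function on a convex body in $\mathbb R^d$ when $d$ is large. No Lipschitz, sparsity or additivity assumption is made. The classical rates $n^{-2/(d+1)}$ for smooth supports and $n^{-4/(d+4)}$ for polytopes suggest an answer exponential in $d$. We show that this is false for broad classes of supports of both types.

For the uniform design on a smooth body with bounded curvature ratio, we determine the minimax risk up to factors free of $n$ and $d$, for all $n\le e^{d^2}$. It is of order $\log(ed/\log n)/\log n$ for $d\le n\le e^d$, and $d^{-1}n^{-2/(d+1)}$ afterwards. Thus $d^{\Theta(1/\varepsilon^2)}$ observations are necessary and sufficient for accuracy $\varepsilon$. On ellipsoids, this risk is attained in polynomial time.

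On every polytope with polynomially many facets, and under every log-concave design, $\exp(d^{1/2+o(1)})$ observations suffice for any fixed accuracy. Polynomially many suffice if the design vanishes on the facets at a fixed positive power, in a sense made precise below. These bounds follow from a Jackson inequality for arbitrary log-concave measures. Some condition on the support is necessary, since there are bodies that require exponentially many observations.

## 1. Introduction

### 1.1. Overview

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a convex body, and let $\mathcal C(\Gamma)$ be the class of convex functions $\Omega\to[-\Gamma,\Gamma]$. We observe
$$Y_i=f_0(X_i)+\epsilon_i,\qquad i=1,\dots,n,$$
where $f_0\in\mathcal C(\Gamma)$, the $X_i$ are i.i.d. with law $\nu$ on $\Omega$, and the errors are i.i.d. $\mathcal N(0,\sigma^2)$, independent of the design. The minimax risk and the sample complexity are
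$$R_\nu(n)=\inf_{\hat f}\sup_{f_0\in\mathcal C(\Gamma)}\mathbb E\int(\hat f-f_0)^2\,d\nu,\qquad n_\nu(\varepsilon)=\min\{n:R_\nu(n)\le\varepsilon^2\Gamma^2\}.$$

In fixed dimension the problem is well understood. Using the entropy bounds of Gao and Wellner [10], Han and Wellner [12] showed that the support determines the rate. It is $n^{-4/(d+4)}$ on polytopes and $n^{-2/(d+1)}$ on smooth bodies, up to a logarithm when $d=2$. Kur, Dagan and Rakhlin [18] proved that bounded least squares attains the second rate for $d\ge4$. Kur, Gao, Guntuboyina and Sen [19] proved that it misses the first for $d\ge5$.

The constants in these results depend on $d$. On the ball, [18] gives the explicit bound $Cd\,n^{-2/(d+1)}$, which is informative only once $n$ exceeds $d^{d/2}$. Neighbouring problems are known to be exponentially hard. These include log-concave density estimation [18] and deterministic approximation of bounded convex functions from function values [13].

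Positive results in high dimensions have used other assumptions. Bizeul and Klartag [2, 3] showed that $1$-Lipschitz functions can be learned from $d^{O(1/\varepsilon^2)}$ observations under strongly log-concave designs; see [9] for Lipschitz convex functions under the Gaussian law. Convex sets can be learned from $\exp(\tilde O(\sqrt d))$ Gaussian observations [17]. Bounded convex functions are far from Lipschitz on the relevant scale. In isotropic position, their gradients can be of order $\sqrt d$ on a constant fraction of the ball, and of order $d$ on a constant fraction of the cube.

The following table summarizes our results, for small fixed $\varepsilon$ and $d\to\infty$. The $s_i$ are the affine functions defining the facets.

| Support | Design | $n_\nu(\varepsilon)$ | Result |
|---|---|---|---|
| smooth, bounded curvature ratio | uniform | $d^{\Theta(1/\varepsilon^2)}$ | Theorem 2.1 |
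| any polytope with $d^{O(1)}$ facets | any log-concave law | at most $\exp(d^{1/2+o(1)})$ | Theorem 4.2 |
| any polytope with $M$ facets | $\prod_i s_i^{\alpha}\times$ log-concave | at most $M^{O(1/(\alpha\varepsilon^2))}$ | Theorem 4.3 |
| worst convex body | uniform | at least $e^{cd}$ | Proposition 2.4 |

So the shape of the support decides whether the curse of dimensionality occurs at all. The order of difficulty familiar from fixed dimension can even be reversed: the ball is exponentially easier than some polytopes.

All the upper bounds start from one observation. If $f:\Omega\to[0,1]$ is convex and differentiable at an interior point $x$, then
$$\langle\nabla f(x),y-x\rangle\le1\qquad\text{for all }y\in\Omega. \tag{1.1}$$
On a smooth body, (1.1) allows a large gradient only in the normal direction, and a change of variables absorbs that direction. On a polytope, (1.1) makes the gradient a convex combination of rescaled facet normals. We then approximate $f$ by polynomials in exponential functions attached to the facets.

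Section 2 treats minimax risks on smooth supports, Section 3 a least squares estimator, and Section 4 polytopes. Section 5 lists what remains open. Proofs are in Appendices A–C, and the known results they use are stated in Appendix D.

### 1.2. Notation and conventions

We write $|\cdot|$ for the Euclidean norm and for volume, $B_d$ for the unit ball, and $\gamma_d$ for the standard Gaussian law. The class of convex functions $\Omega\to[0,1]$ is $\mathcal F$. Except in Section 3, estimators may depend on $\Omega$ and $\nu$. They may be randomized, since averaging over the randomization does not increase the risk.

**Conventions on constants.** The letters $c,C$ denote positive absolute constants. The letters $\mathfrak c,\mathfrak C$ denote positive constants depending only on $\sigma/\Gamma$. None of them depends on $d$.

**Conventions on convex bodies.** If $0\in\operatorname{int}\Omega$, let $\|\cdot\|_\Omega$ be the gauge of $\Omega$, and put $V=\frac12\|\cdot\|_\Omega^2$. Symmetry is not assumed.

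**Smoothness Assumption.** We call $\Omega$ *$\kappa$-round* if, in some affine coordinates, both $V(x)-|x|^2/2$ and $\kappa|x|^2/2-V(x)$ are convex.

The estimation problem is affine invariant, so we always use these coordinates. Ellipsoids are $1$-round.

A $C^2$ body whose principal curvatures lie in $[1,\lambda]$ is $60\lambda^4$-round. Indeed, by Blaschke's rolling theorems we may assume $\lambda^{-1}B_d\subset\Omega\subset2B_d$. At a boundary point $x$ with unit normal $\mathbf n$, write $v=tx+w$ with $w\perp\mathbf n$. Then $\nabla^2V(x)[v,v]=t^2+\mathrm{II}(w,w)/\langle x,\mathbf n\rangle$, which lies between $|v|^2/6$ and $10\lambda^4|v|^2$.

## 2. Global minimax risks

For $n\ge2$, define
$$r(n,d)=\begin{cases}\min\left\{1,\dfrac{\log(ed/\log n)}{\log n}\right\},& n\le e^d,\\[3mm] d^{-1}n^{-2/(d+1)},& n>e^d.\end{cases}$$

**Theorem 2.1.** *Let $\Omega$ be $\kappa$-round and let $\nu$ be uniform on $\Omega$. For all $d\ge2$ and $2\le n\le e^{d^2}$,*
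$$\mathfrak c\,\kappa^{-1}\Gamma^2\,r(n,d)\le R_\nu(n)\le\mathfrak C\,\kappa\,\Gamma^2\,r(n,d).$$
*The lower bound holds for every $n\ge2$.*

For fixed $a\ge1$ we have $r(d^a,d)\to1/a$. Hence, for fixed $\varepsilon\le\mathfrak c/\sqrt\kappa$ and large $d$,
$$d^{\,\mathfrak c/(\kappa\varepsilon^2)}\le n_\nu(\varepsilon)\le d^{\,\mathfrak C\kappa/\varepsilon^2}.$$
The rate of [12] takes over only at $n\approx e^d$, when the risk has already fallen to order $1/d$.

### 2.1. Minimax risk upper bounds

Let $D=d+2$. Let $\Pi_k$ be the orthogonal projection of $L^2(\gamma_D)$ onto the polynomials of degree at most $k$. After a single change of variables, all bounded convex functions are approximated as well as Lipschitz functions in Gaussian space.

**Lemma 2.2.** *In the setting of Theorem 2.1, there is a map $\Psi:\mathbb R^D\to\Omega$ that pushes $\gamma_D$ forward to $\nu$ and satisfies*
$$\|f\circ\Psi-\Pi_k(f\circ\Psi)\|_{L^2(\gamma_D)}^2\le\frac{4\kappa}{k+1}\qquad\text{for all }f\in\mathcal F,\ k\ge0.$$

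### 2.2. Minimax risk lower bounds

The least favourable functions in [12] are supported on disjoint caps. In high dimensions, small disjoint caps cover very little of the boundary. We use all caps at once instead, with heights given by a smoothed random field. Smoothing random functions to obtain lower bounds is also the approach of [2] for Lipschitz classes.

Put $N(k,d)=\#\{\omega\in\mathbb Z^d:|\omega|^2\le k\}$.

**Proposition 2.3.** *In the setting of Theorem 2.1, if $k\ge1$ and $700\,n\Gamma^2\le\sigma^2\sqrt k\,N(k,d)$, then $R_\nu(n)\ge c\Gamma^2/(\kappa k)$.*

The dependence on $\kappa$ cannot be removed. This follows from a variant of Nazarov's random polytope [20].

**Proposition 2.4.** *For every $d\ge10$ there is a convex body whose uniform law satisfies $R_\nu(n)\ge c\Gamma^2$ for all $n\le\mathfrak c\,e^{d/10}$. It can be chosen to be a polytope, or to have a $C^\infty$ boundary with positive curvature.*

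## 3. Least squares estimation

On an ellipsoid no change of variables is needed. Let $\hat f_k$ be the least squares polynomial of degree at most $k$, truncated to $[-\Gamma,\Gamma]$.

**Theorem 3.1.** *Let $\Omega$ be an ellipsoid with uniform law $\nu_0$. Every $f\in\mathcal F$ satisfies*
$$\inf_{\deg P\le k}\int(f-P)^2\,d\nu_0\le\frac{2d+1}{(k+1)(k+1+d)}. \tag{3.1}$$
*If $\nu\le A\nu_0$ and $2\le n\le e^{d^2}$, then for a degree $k$ depending only on $(n,d)$,*
$$\sup_{f_0\in\mathcal C(\Gamma)}\mathbb E\int(\hat f_k-f_0)^2\,d\nu\le\mathfrak C A\,\Gamma^2\,r(n,d).$$

The estimator uses no knowledge of $\Omega$ or $\nu$. It is a linear regression with at most $n$ coefficients, so it runs in time polynomial in both $n$ and $d$. Under the uniform design it is minimax optimal up to a dimension-free factor, by Theorem 2.1.

## 4. Sieved estimation on polytopes

### 4.1. General theory

Let $\ell_0,\dots,\ell_m$ be affine functions on $\mathbb R^d$, and set
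$$\varphi=\log\sum_{a=0}^m e^{\ell_a},\qquad p_a=e^{\ell_a-\varphi}.$$
Assume that $\nabla^2\varphi$ is positive definite. Let $\mathcal S_k$ be the span of the products $p_{a_1}\cdots p_{a_k}$. This space contains the constants and has dimension at most $(m+1)^k$.

**Theorem 4.1.** *Let $\beta\ge0$. Let $\mu$ be a probability measure on a convex body whose density is $e^{-\beta\varphi}$ times a log-concave function. For every Lipschitz $f$ and every $k\ge1$,*
$$\inf_{s\in\mathcal S_k}\int(f-s)^2\,d\mu\le\frac{1}{(k+1)(k+\beta)}\int\big\langle(\nabla^2\varphi)^{-1}\nabla f,\nabla f\big\rangle\,d\mu.$$

The error decays like $k^{-2}$ even when $\beta=0$. This is the source of the square root in Theorem 4.2.

The proof is a discrete counterpart of the spectral monotonicity of Klartag and Putterman [16]. Bizeul and Klartag [3] use that monotonicity to obtain polynomial approximation under strongly log-concave laws; see also [8]. We replace the heat flow by sampling from the exponential family $(p_a)$. We analyse the samples with the up and down operators from the theory of high-dimensional expanders [1, 14].

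### 4.2. Application in multivariate convex regression

Let $\Omega=\{x:s_i(x)\ge0,\ 1\le i\le M\}$ be a polytope, where the $s_i$ are nonconstant affine functions. Let $0<\varepsilon<1$.

**Theorem 4.2.** *Let $\nu$ have an arbitrary log-concave density on $\Omega$, and put $\lambda=\log(M/\varepsilon)$. Then*
$$\log n_\nu(\varepsilon)\le\mathfrak C\,\frac{\sqrt d}{\varepsilon^2}\exp\Big(C\sqrt{\lambda\log(1+\lambda)}\Big).$$
*In particular, $n_\nu(\varepsilon)\le\exp(d^{1/2+o(1)})$ if $\varepsilon$ is fixed and $M\le d^{O(1)}$.*

Nothing is assumed about the angles between the facets or about dependence among the covariates.

**Theorem 4.3.** *Let $0<\alpha\le1$, and let the density of $\nu$ be $\prod_{i}s_i^\alpha$ times a log-concave function. Then*
$$n_\nu(\varepsilon)\le\mathfrak C\,(M/\varepsilon)^{C/(\alpha\varepsilon^2)}.$$

For example, this covers Dirichlet and product Beta designs with parameters at least $1+\alpha$, conditioned on any convex set of positive probability.

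## 5. Discussion

### 5.1. The exponent for polytopes

We have no matching lower bounds for Theorems 4.2 and 4.3, and we do not claim that $\sqrt d$ is optimal. It is open whether a number of observations polynomial in $M$ suffices for every log-concave design at fixed accuracy. By Proposition 2.4, no subexponential bound can hold for all polytopes regardless of $M$.

### 5.2. Smooth supports

The two sides of Theorem 2.1 differ by a factor $\kappa^2$, and the exact dependence on $\kappa$ is unknown. The upper bound stops at $n=e^{d^2}$, where the risk is already exponentially small in $d$. We claim computational efficiency only for ellipsoids.

## Appendix A: Proofs for Section 2

Let $\mu_\partial$ be the cone measure on $\partial\Omega$. A uniform point of $\Omega$ is $X=r\Theta$, where $\Theta\sim\mu_\partial$ and $r$ is independent with density $dr^{d-1}$ on $[0,1]$. Likewise, a vector with density proportional to $e^{-V}$ is $Z=R\Theta$, with $R\sim\chi_d$ independent of $\Theta$.

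For smooth $f\in\mathcal F$, put $b(x)=\langle\nabla f(x),x\rangle$, and let $h_\Omega$ be the support function of $\Omega$. By (1.1) and an integration by parts in $r$,
$$0\le h_\Omega(\nabla f)\le1+b,\qquad \mathbb E\,b(X)=d\,\big(\mathbb Ef(\Theta)-\mathbb Ef(X)\big)\le d. \tag{A.1}$$
In particular $b\ge-1$, so $\mathbb E\,b(X)_+\le d+1$.

By dilation and mollification, the members of $\mathcal F$ that are smooth on a neighbourhood of $\Omega$ are dense in $\mathcal F$ for the $L^2$ norm. It therefore suffices to prove approximation bounds for such functions.

**Proof of Lemma 2.2.** On $\mathbb R^D=\mathbb R^d\times\mathbb R^2$, let
$$\bar V(z,g)=V(z)+|g|^2/2,\qquad \rho=\sqrt{2\bar V}.$$
Under the law proportional to $e^{-\bar V}$, the variables $\|z\|_\Omega^2$ and $|g|^2$ are independent $\chi^2_d$ and $\chi^2_2$ variables, independent of the direction of $z$. Hence $x=z/\rho$ is uniform on $\Omega$ and independent of $\rho$. Also $\mathbb E\rho^{-2}=1/d$.

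Put $\bar f(z,g)=f(z/\rho)$, $\omega=(z,g)/\rho$, $\xi=(\nabla f(x),0)$ and $b=b(x)=\langle\xi,\omega\rangle$. Since $\nabla\rho=\nabla\bar V(\omega)$,
$$\nabla\bar f=\zeta/\rho,\qquad \zeta=\xi-b\,\nabla\bar V(\omega).$$
We claim that
$$|\zeta|^2\le\kappa(1+2b_+). \tag{A.2}$$
The conjugate $\bar V^*$ is $\kappa^{-1}$-strongly convex, and $\bar V^*(\xi)=\frac12h_\Omega(\nabla f(x))^2$.

Suppose first that $b\ge0$. At the point $b\nabla\bar V(\omega)$, the function $\bar V^*$ has value $b^2/2$ and gradient $b\omega$. Moreover $\langle\omega,\zeta\rangle=0$. Strong convexity and (A.1) give
$$(1+b)^2\ge2\bar V^*(\xi)\ge b^2+|\zeta|^2/\kappa,$$
which is (A.2).

If $b<0$, use the inequality $|\cdot|^2\le2\kappa\bar V^*$. It gives $|\xi|\le\sqrt\kappa(1+b)$ and $|\nabla\bar V(\omega)|\le\sqrt\kappa$. Hence $|\zeta|\le\sqrt\kappa$, and (A.2) holds again.

By (A.2) and independence,
$$\mathbb E|\nabla\bar f|^2\le\kappa(2d+3)/d\le4\kappa.$$

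By (D1), the Brenier map $T$ from $\gamma_D$ to the law proportional to $e^{-\bar V}$ is $1$-Lipschitz and has a Lipschitz inverse. Let $\Psi$ be $T$ followed by $(z,g)\mapsto z/\rho$. Then $f\circ\Psi=\bar f\circ T$ is bounded and locally Lipschitz off one point, and $\int|\nabla(f\circ\Psi)|^2d\gamma_D\le4\kappa$. So it belongs to $H^1(\gamma_D)$, and (D2) finishes the proof. ∎

**Proof of the upper bound in Theorem 2.1.** By auxiliary randomization, draw i.i.d. $W_i\sim\gamma_D$ with $\Psi(W_i)=X_i$. Let $E=\{w:|w|\le5\sqrt D\}$, so that $\gamma_D(E^c)\le e^{-8D}$. Writing $\Pi_k(w,w')$ for the kernel of $\Pi_k$, set
$$\hat F(w)=\mathbf 1_E(w)\,\frac1n\sum_{i=1}^nY_i\,\Pi_k(w,W_i).$$
Let $\hat f(x)$ be the average of $\hat F$ under $\gamma_D$ conditioned on $\Psi=x$. Jensen's inequality, the bias–variance decomposition and Lemma 2.2 give
$$R_\nu(n)\le\frac{16\kappa\Gamma^2}{k+1}+\Gamma^2e^{-8D}+(\sigma^2+\Gamma^2)\frac{N_k}n,\qquad N_k=\int_E\Pi_k(w,w)\,d\gamma_D(w). \tag{A.3}$$

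*Case $n\le e^d$.* Put $t=\log n$, $a=\log(ed/t)\ge1$ and $k=\lfloor ct/a\rfloor$. Then $N_k\le\binom{D+k}k\le(3ed/k)^k$, read as $1$ when $k=0$. For small $c$,
$$\log N_k\le\frac{ct}a\Big(a+\log\frac{3a}c\Big)\le\frac t2.$$
Each term of (A.3) is then at most $\mathfrak C\kappa\Gamma^2r(n,d)$.

*Case $e^d<n\le e^{d^2}$.* For $k\ge D$, Mehler's formula (D2) with $\tau=e^{-D/k}$ gives
$$\Pi_k(w,w)\le e^D(2k/D)^{D/2}e^{|w|^2/2}.$$
Since $(2\pi)^{-D/2}|E|\le(25e)^{D/2}$, we obtain $N_k\le(C_0k/D)^{D/2}$ with $C_0=50e^3$.

Take $k=\lfloor Dn^{2/(d+4)}/(2C_0)\rfloor$. If $k<D$, then $r(n,d)\ge c/d$. The bound then follows from the first case, because $R_\nu$ is nonincreasing.

If $k\ge D$, then $N_k/n\le2^{-D/2}n^{-2/(d+4)}$. So (A.3) is at most $\mathfrak C\kappa\Gamma^2d^{-1}n^{-2/(d+4)}$. Finally, $n^{-2/(d+4)}\le e^6n^{-2/(d+1)}$ for $n\le e^{d^2}$. ∎

**Proof of Proposition 2.3.** Write $N=N(k,d)$ and $L=\sqrt{2\pi\kappa k}$.

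*Step 1: a random field.* By (D1), a $\sqrt\kappa$-Lipschitz map sends $Z$ to a standard Gaussian vector. Apply $2\pi\Phi$ to each coordinate, where $\Phi$ is the normal distribution function. This gives a $\sqrt{2\pi\kappa}$-Lipschitz map $U$ such that $U(Z)$ is uniform on $[0,2\pi]^d$.

With i.i.d. standard normal coefficients $\xi_\omega,\xi'_\omega$, define on $\mathbb R^d$
$$g(u)=\frac1{\sqrt N}\sum_{\omega\in\mathbb Z^d,\ |\omega|^2\le k}\big(\xi_\omega\cos\langle\omega,u\rangle+\xi_\omega'\sin\langle\omega,u\rangle\big),$$
$$h(u)=\int\operatorname{sign}g\big(u+v/\sqrt k\big)\,d\gamma_d(v).$$
Each $g(u)$ is standard normal. We have $|h|\le1$, and $h$ is $\sqrt k$-Lipschitz. For every $u$,
$$\mathbb E\,h(u)g(u)=\sqrt{\frac2\pi}\,\frac1N\sum_\omega e^{-|\omega|^2/(2k)}\ge\sqrt{\frac2{\pi e}}>0.48.$$

*Step 2: passage to the boundary.* Since $\mathbb ER\le\sqrt d$ and $\operatorname{Var}R\le1$, Chebyshev's inequality gives an interval $J=[r_0,r_0+1/(10L)]$ with $0\le r_0\le3\sqrt d$ and $\mathbb P(R\in J)\ge1/(70L)$. For $\theta\in\partial\Omega$, put
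$$H(\theta)=h(U(r_0\theta)),\qquad G(\theta)=\mathbb E_R\big[g(U(R\theta))\mid R\in J\big].$$
Then $H$ is $3L\sqrt d$-Lipschitz. As $|\theta|\le1$, we have $|H(\theta)-h(U(R\theta))|\le0.1$ when $R\in J$. Since $\mathbb E|g(u)|<0.8$, it follows that
$$\mathbb E\int HG\,d\mu_\partial\ge0.4,\qquad \mathbb E\int G^2\,d\mu_\partial\le1. \tag{A.4}$$

For a fixed function $a:\partial\Omega\to[-1,1]$, the variable $\int aG\,d\mu_\partial$ is centred Gaussian. Apply Bessel's inequality to $a(\Theta)\mathbf 1_J(R)/\mathbb P(R\in J)$ and the orthonormal functions $e^{i\langle\omega,U(Z)\rangle}$. This gives
$$\operatorname{Var}\int aG\,d\mu_\partial\le v:=70L/N. \tag{A.5}$$

*Step 3: a convex function that encodes $H$.* Let $\delta=1/(90dL^2)$ and
$$f(x)=\max\Big\{-3,\ \sup_{y\in\partial\Omega}\Big[H(y)+\frac{\langle\nabla V(y),x\rangle-1}\delta\Big]\Big\}.$$
For $\theta,y\in\partial\Omega$, strong convexity of $V$ gives $\langle\nabla V(y),\theta\rangle\le1-|\theta-y|^2/2$, with equality at $y=\theta$. So $f$ is convex with values in $[-3,1]$ on $\Omega$, and $f(r\theta)=-3$ when $1-r\ge4\delta$.

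On the layer $1-\delta\le r\le1$ we have
$$0\le f(r\theta)+\frac{1-r}\delta-H(\theta)\le\sup_{t\ge0}\Big(3L\sqrt d\,t-\frac{t^2}{4\delta}\Big)=0.1. \tag{A.6}$$
This layer has probability at least $d\delta/2$, whereas $\nu(f\ne-3)\le4d\delta$. We take the random function $f_0=\Gamma f/3$ as a prior.

*Step 4: the information bound.* Let $\hat f$ be any estimator of $f$. Average $\hat f(r\theta)+(1-r)/\delta$ over the conditional law of $r$ given $r\ge1-\delta$, and truncate the result to $[-1,1]$. Call it $\hat a(\theta)$. By (A.4), (A.6) and the Cauchy–Schwarz inequality,
$$\mathbb E\int\hat aG\,d\mu_\partial\ge0.3-\Big(\frac{2}{d\delta}\,\mathbb E\|\hat f-f\|^2_{L^2(\nu)}\Big)^{1/2}.$$

Now compare the joint law of $g$ and the data with the law under which the data are independent of $g$ and have regression function $-\Gamma$. The Kullback–Leibler divergence of the first law from the second is at most $I=4nd\delta\,\Gamma^2/\sigma^2$. Under the second law, $\int\hat aG\,d\mu_\partial$ is sub-Gaussian with variance parameter $v$, by (A.5). The Donsker–Varadhan inequality and the hypothesis therefore give
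$$\mathbb E\int\hat aG\,d\mu_\partial\le\sqrt{2vI}\le\Big(\frac{7n\Gamma^2}{\sigma^2NL}\Big)^{1/2}\le0.1.$$
Hence $\mathbb E\|\hat f-f\|_{L^2(\nu)}^2\ge0.02\,d\delta\ge c/(\kappa k)$. ∎

**Proof of the lower bound in Theorem 2.1.** It suffices to find $k_1\le C/r(n,d)$ with $\sqrt{k_1}N(k_1,d)\ge n$. Proposition 2.3 then applies with $k=\lceil(700\Gamma^2/\sigma^2)^2\rceil k_1$. We use the elementary counts
$$N(k,d)\ge2^k\binom dk\ge(2d/k)^k\quad(k\le d),\qquad N(k,d)\ge(k/d)^{d/2}\quad(k\ge d).$$
Let $t=\log n$.

- If $t>d$, take $k_1=\lceil dn^{2/(d+1)}\rceil$.
- If $d/8<t\le d$, take $k_1=\lceil e^2d\rceil$.
- If $t\le d/8$, put $a=\log(ed/t)>3$ and take $k_1=\lceil2t/a\rceil$. Then $k_1\le2.2t\le d$ and $\log(2d/k_1)\ge a/2$, so $N(k_1,d)\ge e^t$. ∎

**Proof of Proposition 2.4.** Let $\zeta$ be the first coordinate of a uniform unit vector, and put $q=\mathbb P(2\zeta>1-1/d)\le e^{-d/10}$. The density of $\zeta$ is proportional to $(1-t^2)^{(d-3)/2}$. Its logarithmic derivative is at most $-cd$ on $[0.45,1)$ and at least $-Cd$ on $[0.45,0.6]$. Hence
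$$\mathbb P\big(1-\tfrac1{2d}\le r\zeta\le1\big)\ge cq\qquad\text{for }2-2/d\le r\le2. \tag{A.7}$$

Take $M=\lfloor1/(2q)\rfloor$ independent uniform unit vectors $w_i$. Inside $2B_d$, define
$$K=\{x:\langle w_i,x\rangle\le1\text{ for all }i\},\qquad C_i=\{x:\langle w_i,x\rangle>1-1/d\},$$
$$G_i=\{x:1-\tfrac1{2d}\le\langle w_i,x\rangle\le1\}\setminus\bigcup_{j\ne i}C_j.$$
The $G_i$ are disjoint subsets of $K$, and $|C_i|\le q|2B_d|$.

At least half of $2B_d$ has radius in the range of (A.7). Each such point lies in $G_i$ with probability at least $cq(1-Mq)\ge cq/2$. So some choice of the $w_i$ gives $\sum_i|G_i|\ge c_1|2B_d|$, with $c_1$ absolute.

Fix this choice. Let $\Omega\subset K$ be any convex body with $|K\setminus\Omega|\le c_1|2B_d|/2$; it may be a polytope, or smooth with positive curvature. Then $\sum_i\nu(G_i)\ge c$ and $\nu(C_i)\le Cq$.

For $S\subset\{1,\dots,M\}$, let
$$f_S(x)=\Gamma\max_{i\in S}\big[1-d(1-\langle w_i,x\rangle)\big]_+,\qquad f_\emptyset=0.$$
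These functions belong to $\mathcal C(\Gamma)$. On $G_i$, we have $f_S\ge\Gamma/2$ if $i\in S$, and $f_S=0$ otherwise. Adding $i$ to $S$ changes $f_S$ only on $C_i$, so the two laws of the data have divergence at most $Cnq\Gamma^2/\sigma^2$. Assouad's lemma, applied to the losses on the disjoint sets $G_i$, proves the claim. ∎

## Appendix B: Proofs for Section 3

**Proof of Theorem 3.1.** We may take $\Omega=B_d$ and $f$ smooth. Then (A.1) reads $|\nabla f|\le1+b$. Therefore
$$\mathcal Q(f):=\int\big(|\nabla f|^2-\langle x,\nabla f\rangle^2\big)\,d\nu_0\le\int(1+2b)\,d\nu_0\le2d+1.$$

The nonnegative form $\mathcal Q$ belongs to the operator $u\mapsto-\operatorname{div}((I-xx^\top)\nabla u)$, and integration by parts produces no boundary term. On polynomials of degree $j$, this symmetric operator acts as multiplication by $j(j+d)$, modulo lower degrees. So the orthogonal polynomials of degree $j$ are eigenfunctions with eigenvalue $j(j+d)$.

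Let $f_j$ be the corresponding components of $f$. Bessel's inequality for $\mathcal Q$ gives $\sum_jj(j+d)\|f_j\|^2\le\mathcal Q(f)$, which proves (3.1).

By (D6), the risk of $\hat f_k$ is at most
$$C(\sigma^2+\Gamma^2)\binom{d+k}k\frac{1+\log n}n+\frac{32A\Gamma^2(2d+1)}{(k+1)(k+1+d)}.$$
For $n\le e^d$, use the degree from the first case of the upper bound in Appendix A.

For $n>e^d$, consider $k=\lfloor\frac d{4e}(n/\log n)^{1/(d+2)}\rfloor$. If $k<d$, then $r(n,d)\ge c/d$, and we use the degree chosen for $\lfloor e^d\rfloor$ instead. If $k\ge d$, then $\binom{d+k}k\le(2ek/d)^d$, and the risk is at most $\mathfrak CA\Gamma^2d^{-1}(n/\log n)^{-2/(d+2)}$. For $n\le e^{d^2}$, this is at most $\mathfrak CA\Gamma^2r(n,d)$. ∎

## Appendix C: Proofs for Section 4

**Proof of Theorem 4.1.** Write $\mathcal G(u)=\langle(\nabla^2\varphi)^{-1}\nabla u,\nabla u\rangle$. Let $X\sim\mu$. Given $X$, let $A_1,A_2,\dots$ be i.i.d. with $\mathbb P(A_i=a\mid X)=p_a(X)$.

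Given $A_1,\dots,A_j$, the density of $X$ is $e^{-(j+\beta)\varphi}$ times a log-concave function. So for $j\ge1$ and Lipschitz $u$, (D3) gives
$$\operatorname{Var}\big(u(X)\mid A_1,\dots,A_j\big)\le\frac1{j+\beta}\,\mathbb E\big[\mathcal G(u)(X)\mid A_1,\dots,A_j\big]. \tag{C.1}$$

Let $\mathcal H_j$ be the space of symmetric functions of $(A_1,\dots,A_j)$, with the $L^2$ inner product. Let $\mathsf D:\mathcal H_{j+1}\to\mathcal H_j$ be conditional expectation. By exchangeability, its adjoint $\mathsf U$ averages a function over the $j+1$ ways of omitting one argument. Put
$$e(g)=\|g\|^2-\|\mathsf Dg\|^2,\qquad e^+(g)=\|g\|^2-\|\mathsf Ug\|^2,\qquad b_j=j(j-1+\beta).$$
For $h\in L^2(\mu)$, write $h_j=\mathbb E[h(X)\mid A_1,\dots,A_j]$.

*Step 1.* We show that for $j\ge2$ and $g\in\mathcal H_j$,
$$e(g)\le\frac{b_{j+1}}{b_j}\,e^+(g). \tag{C.2}$$
Let $\mathbf A=(A_1,\dots,A_{j-1})$, $u(x)=\sum_ap_a(x)g(\mathbf A,a)$ and $w=\mathbb E\operatorname{Var}(g\mid\mathbf A,X)$. Expanding the square gives
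$$\|\mathsf Ug\|^2=\frac1{j+1}\|g\|^2+\frac j{j+1}\,\mathbb E\,u(X)^2.$$
Hence $e^+(g)=\frac j{j+1}w$.

If $A$ has law $p(x)$ and $\mathbf A$ is fixed, then $\nabla u(x)=\operatorname{Cov}(g(\mathbf A,A),\nabla\ell_A)$ and $\nabla^2\varphi(x)=\operatorname{Cov}(\nabla\ell_A)$. The Cauchy–Schwarz inequality gives $\mathcal G(u)(X)\le\operatorname{Var}(g\mid\mathbf A,X)$. By the law of total variance and (C.1),
$$e(g)=w+\mathbb E\operatorname{Var}(u(X)\mid\mathbf A)\le\frac{j+\beta}{j-1+\beta}\,w.$$
This proves (C.2).

*Step 2.* Let $h\perp\mathcal S_k$ and $B_j=b_j/b_{k+1}$. We show by induction that for $j\ge k+1$,
$$\langle g,h_j\rangle^2\le B_j\|h_j\|^2e(g)\qquad\text{for all }g\in\mathcal H_j. \tag{C.3}$$
Orthogonality to $\mathcal S_k$ means exactly that $h_k=0$. So for $g\in\mathcal H_{k+1}$ we have $\langle g,h_{k+1}\rangle=\mathbb E[(g-\mathsf Dg)h_{k+1}]$. This gives the case $j=k+1$.

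Assume (C.3) for $j$. Put $v=\|h_j\|^2$ and $v'=\|h_{j+1}\|^2$. For $g\in\mathcal H_{j+1}$,
$$\langle g,h_{j+1}\rangle=\langle g-\mathsf{UD}g,h_{j+1}\rangle+\langle\mathsf Dg,h_j\rangle,\qquad e(g)=\|g-\mathsf{UD}g\|^2+e^+(\mathsf Dg).$$
By (C.2) and (C.3), $\langle\mathsf Dg,h_j\rangle^2\le B_{j+1}v\,e^+(\mathsf Dg)$. The Cauchy–Schwarz inequality now yields
$$\langle g,h_{j+1}\rangle^2\le(v'+B_{j+1}v)\,e(g). \tag{C.4}$$

Take $g=h_{j+1}$ in (C.4), so that $e(g)=v'-v$. We get $vv'\le B_{j+1}v(v'-v)$. If $v>0$, it follows that $v'+B_{j+1}v\le B_{j+1}v'$. The same holds if $v=0$, because $B_{j+1}\ge1$. Substituting into (C.4) completes the induction.

*Step 3.* Let $\mathcal E=\int\mathcal G(f)\,d\mu$. By (C.1), $f_j\to f(X)$ in $L^2$, and
$$\sum_{i>j}e(f_i)=\mathbb E\big(f(X)-f_j\big)^2\le\frac{\mathcal E}{j+\beta}.$$
Since $\sum_{i>j}1/b_i\sim1/j$, this forces $\liminf_jb_je(f_j)\le\mathcal E$. Take $g=f_j$ in (C.3) and pass to the limit along a subsequence:
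$$\Big(\int fh\,d\mu\Big)^2\le\frac{\mathcal E}{b_{k+1}}\int h^2\,d\mu.$$
The theorem follows by taking for $h$ the component of $f$ orthogonal to $\mathcal S_k$. ∎

**Preliminaries for Theorems 4.2 and 4.3.** Put $\eta=\varepsilon^2/12$. It is enough to find a convex body $\Omega_1\subset\Omega$ and a space $\mathcal S_k$ such that
$$\nu(\Omega_1)\ge1-2\eta,\qquad \sup_{f\in\mathcal F}\ \inf_{s\in\mathcal S_k}\int_{\Omega_1}(f-s)^2\,d\nu\le\eta. \tag{C.5}$$
Indeed, the orthogonal series estimator in the space $\mathbf 1_{\Omega_1}\mathcal S_k$ then has risk at most $6\eta\Gamma^2+(\sigma^2+\Gamma^2)(m+1)^k/n$. Consequently,
$$n_\nu(\varepsilon)\le\mathfrak C\varepsilon^{-2}(m+1)^k. \tag{C.6}$$

*Gradients.* Let $f\in\mathcal F$ be differentiable at an interior point $x$. By (1.1) and Farkas' lemma,
$$1-\langle\nabla f(x),y-x\rangle=\lambda_0+\sum_i\lambda_is_i(y)\qquad\text{for all }y,$$
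with all $\lambda_i\ge0$. Thus $\nabla f(x)=-\sum_i\lambda_i\nabla s_i$ and $\sum_i\lambda_is_i(x)\le1$. For every norm $\|\cdot\|$, it follows that
$$\|\nabla f(x)\|\le\max_i\frac{\|\nabla s_i\|}{s_i(x)}. \tag{C.7}$$

*Scales.* Normalize $\int s_i\,d\nu=1$. Let $\delta=\eta/(2M)$, and define $t_i$ by $\nu(s_i\le t_i)=\delta$. By (D5), $t_i\ge c\delta$. The convex body
$$\Omega_0=\{x:t_i\le s_i(x)\le1/\delta\text{ for all }i\}$$
has $\nu(\Omega_0)\ge1-\eta$. It lies in the interior of $\Omega$, so every $f\in\mathcal F$ is Lipschitz on it.

Let $\mathcal A$ be the set of pairs $(i,u)$ with $u=2^jt_i$ and $0\le j\le\lceil\log_2(1/(c\delta^2))\rceil$. Then $m:=\#\mathcal A\le CM\log(M/\varepsilon)$. For every $x\in\Omega_0$ and every $i$, some $(i,u)\in\mathcal A$ satisfies
$$s_i(x)\le u\le2s_i(x). \tag{C.8}$$

*Hessians.* We always take $\ell_0=0$. Put
$$Z=1+\sum_{a\in\mathcal A}e^{\ell_a},\qquad Q=\sum_{a\in\mathcal A}e^{\ell_a}\nabla\ell_a\nabla\ell_a^\top.$$
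Then $\nabla^2\varphi=Q/Z-\nabla Z\nabla Z^\top/Z^2$. By Cauchy–Schwarz, $\nabla Z\nabla Z^\top\preceq(Z-1)Q$. Hence
$$Q/Z^2\preceq\nabla^2\varphi\preceq Q. \tag{C.9}$$
The vectors $\nabla s_i$ span $\mathbb R^d$, so $Q$ is positive definite in both constructions below.

**Proof of Theorem 4.3.** For $a=(i,u)$, take $e^{\ell_a}=m^{-1}e^{-s_i/u}$. Then $Z\le2$ on $\Omega$. Let
$$S=\sum_i\frac{\nabla s_i\nabla s_i^\top}{s_i^2},$$
which is the Hessian of $-\sum_i\log s_i$.

We have $y^2e^{-y}\le\frac83\int_{y/2}^yte^{-t}dt$. So the sum of $y^2e^{-y}$ over a geometric sequence of ratio $2$ is at most $3$. By (C.9), $\nabla^2\varphi\preceq3S/m$ in the interior of $\Omega$. The density of $\nu$ is therefore $e^{-\beta\varphi}$ times a log-concave function, with $\beta=\alpha m/3$.

On $\Omega_0$, (C.8) and (C.9) give $\nabla^2\varphi\succeq S/(16em)$. By (C.7), $\mathcal G(f)\le16em$ there. Apply Theorem 4.1 to $\nu$ conditioned on $\Omega_0$. The squared error is at most $48e/(\alpha(k+1))$.

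So (C.5) holds with $\Omega_1=\Omega_0$ and $k=\lceil48e/(\alpha\eta)\rceil$. Now apply (C.6). ∎

**Proof of Theorem 4.2.** With equal weights, $\mathcal G(f)$ is of order $m$, as above. We choose weights that replace $m$ by essentially $d$. Put
$$L=3+2\log m,\qquad B=\exp\sqrt{\log(e/\delta)\,\log L}.$$

*Step 1: regular scales.* Let $q_i(u)=\int e^{-s_i/u}d\nu$. For $(i,u)\in\mathcal A$ we have $q_i(u)\ge\delta/e$. Let $j\ge0$ be the least integer with
$$q_i(L^{j+1}u)\le B\,q_i(L^ju).$$
Since $q_i\le1$, we have $B^j\le e/\delta$, and hence $L^j\le B$. For $a=(i,u)$, define
$$y_a=\frac{s_i}{L^ju},\qquad v_a=\nabla y_a,\qquad q_a=\int e^{-y_a}\,d\nu.$$
Then
$$\int e^{-y_a/L}\,d\nu\le Bq_a. \tag{C.10}$$
By (C.8), for every $x\in\Omega_0$ and every $i$, some $a\in\mathcal A$ satisfies
$$\frac{\nabla s_i}{s_i(x)}=\frac{v_a}{y_a(x)},\qquad \frac1{2B}\le y_a(x)\le1. \tag{C.11}$$

*Step 2: weights.* We use the $D$-optimality argument of Kiefer and Wolfowitz [15]. Over all $\rho_a\ge0$ with $\sum_a\rho_aq_a=1$, maximize $\int\log\det H\,d\nu$, where
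$$H(x)=\sum_a\rho_ae^{-y_a(x)}v_av_a^\top.$$
The functions $e^{-y_a}$ are bounded above and below on $\Omega$. So a maximizer exists, and its $H$ is uniformly positive definite on $\Omega$. Differentiating towards the $a$-th vertex of the constraint simplex gives
$$\int v_a^\top H^{-1}v_a\,d\nu_a\le d,\qquad\text{where } d\nu_a=q_a^{-1}e^{-y_a}\,d\nu.$$
Hence the set $O_a=\{x\in\Omega:v_a^\top H(x)^{-1}v_a>3d\}$ satisfies $\nu_a(O_a)\le1/3$.

*Step 3: amplification.* We need a bound that holds for all relevant $a$ simultaneously. Let
$$\tilde H(x)=\sum_a(\rho_a+m^{-1})\,e^{-y_a(x)/L}v_av_a^\top,\qquad \tilde O_a=\{x\in\Omega:v_a^\top\tilde H(x)^{-1}v_a>3d\}.$$

Take $x,z\in\Omega$ and put $x'=x/L+(1-1/L)z$. Every $y_b$ is affine and nonnegative on $\Omega$, so $y_b(x')\ge y_b(x)/L$. Therefore $H(x')\preceq\tilde H(x)$. This shows that
$$\tfrac1L\tilde O_a+\big(1-\tfrac1L\big)\Omega\subset O_a.$$
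The measure $\nu_a$ is log-concave. By (D4), $\nu_a(\tilde O_a)\le\nu_a(O_a)^L\le e^{-L}$. Consequently,
$$\nu\big(\tilde O_a\cap\{y_a\le1\}\big)\le e^{1-L}.$$

On $\{y_a\le1\}$ we also have $\tilde H\succeq v_av_a^\top/(em)$, so $v_a^\top\tilde H^{-1}v_a\le em$ there. For $x\in\Omega_0$, set
$$\Lambda(x)=\max\{v_a^\top\tilde H(x)^{-1}v_a:\ y_a(x)\le1\}.$$
A union bound gives
$$\int_{\Omega_0}\Lambda\,d\nu\le3d+m\cdot em\cdot e^{1-L}\le4d. \tag{C.12}$$

*Step 4: the sieve.* Put $\theta=\eta/(2B)$, and take
$$e^{\ell_a}=\theta(\rho_a+m^{-1})\,e^{-y_a/L}.$$
By (C.10), $\int(Z-1)\,d\nu\le\theta(B+1)\le\eta$. Since $Z$ is convex, $\Omega_1=\Omega_0\cap\{Z\le2\}$ is a convex body, and $\nu(\Omega_1)\ge1-2\eta$.

On $\Omega_1$, (C.9) gives $\nabla^2\varphi\succeq\theta\tilde H/(4L^2)$. By (C.7), (C.11) and (C.12), every $f\in\mathcal F$ satisfies
$$\int_{\Omega_1}\mathcal G(f)\,d\nu\le\frac{4L^2}\theta\cdot4B^2\cdot4d=\frac{128L^2B^3d}\eta.$$

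Apply Theorem 4.1 with $\beta=0$ to $\nu$ conditioned on $\Omega_1$. It gives (C.5) with
$$k=\big\lceil12LB^{3/2}\sqrt d/\eta\big\rceil.$$
Finally, $L$, $\log(m+1)$ and $\log(e/\delta)$ are all at most $C\lambda$. The theorem now follows from (C.6). ∎

## Appendix D: Auxiliary results

**(D1) Caffarelli's theorem [6].** Let $e^{-W_0}$ and $e^{-W_1}$ be log-concave probability densities on a Euclidean space. Suppose that $a|x|^2/2-W_0$ and $W_1-b|x|^2/2$ are convex, where $a,b>0$. Then the Brenier map from the first density to the second is $\sqrt{a/b}$-Lipschitz.

**(D2) Hermite expansions.** For $F\in H^1(\gamma_D)$,
$$\|F-\Pi_kF\|_{L^2(\gamma_D)}^2\le\frac1{k+1}\int|\nabla F|^2\,d\gamma_D.$$
For $0<\tau<1$, the orthonormal Hermite polynomials satisfy Mehler's formula
$$\sum_\alpha\tau^{|\alpha|}h_\alpha(w)^2=(1-\tau^2)^{-D/2}\exp\Big(\frac{\tau|w|^2}{1+\tau}\Big).$$

**(D3) The Brascamp–Lieb inequality [5].** Let $\varphi$ be smooth with $\nabla^2\varphi\succ0$, and let $t>0$. If a probability density on a convex body is $e^{-t\varphi}$ times a log-concave function, then every Lipschitz $u$ satisfies
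$$\operatorname{Var}u\le t^{-1}\,\mathbb E\langle(\nabla^2\varphi)^{-1}\nabla u,\nabla u\rangle.$$

**(D4) Log-concavity of measures [4].** If $\mu$ has a log-concave density, $0<t<1$, and Borel sets satisfy $tA+(1-t)B\subset O$, then $\mu(O)\ge\mu(A)^t\mu(B)^{1-t}$.

**(D5) Small ball bound [7].** If $X$ is log-concave and $s$ is affine with $\mathbb E|s(X)|=1$, then $\mathbb P(|s(X)|\le t)\le Ct$ for all $t>0$.

**(D6) Truncated least squares [11, Theorem 11.3].** Suppose $|f_0|\le\Gamma$. The least squares estimator over an $N$-dimensional linear space $\mathcal L$, truncated to $[-\Gamma,\Gamma]$, has risk at most
$$C(\sigma^2\vee\Gamma^2)\frac{N(1+\log n)}n+8\inf_{g\in\mathcal L}\int(g-f_0)^2\,d\nu.$$
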